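\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^N}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Existence and bifurcation of vacuum black holes\\ with only two Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
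\maketitle

\begin{abstract}
We look for stationary, asymptotically flat black hole solutions of the vacuum Einstein equation
\[
\Ric(g)=0
\]
in $D$ spacetime dimensions. By the rigidity theorem, an analytic rotating solution with nondegenerate horizon has at least two commuting Killing fields. Reall conjectured that there are higher dimensional solutions with exactly two. We prove this for every sufficiently large odd $D$. We first reduce the linearized equation along the Myers--Perry branch with equal spins to a scalar problem and locate its bifurcation points. We then impose the symmetry of a regular simplex, and show that the bifurcating black holes lose all rotational Killing fields but one.
\end{abstract}

\section{Introduction}

This paper is concerned with the vacuum Einstein equation
\begin{equation}\label{einstein}
\Ric(g)=0,
\end{equation}
where $g$ is a stationary, asymptotically flat Lorentzian metric describing a black hole in dimension $D\ge5$. Hollands, Ishibashi and Wald \cite{HIW} and Moncrief and Isenberg \cite{MI} extended Hawking's rigidity theorem to this setting: an analytic rotating solution with nondegenerate horizon has a rotational Killing field commuting with the stationary one.

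The explicit solutions, such as those of Myers and Perry \cite{MP} and the black ring \cite{ER}, are more symmetric than this. They have $\lfloor(D-1)/2\rfloor$ commuting rotations. In 2002 Reall \cite{Reall} conjectured that there are higher dimensional stationary, asymptotically flat vacuum black holes with exactly two commuting Killing fields. The conjecture is supported by the approximate helical black rings of \cite{EHNO} and by the numerical zero modes of \cite{DFMRS}. Katona and Lucietti \cite{KL} found examples with a single axial symmetry in five dimensional supergravity, but these carry a Maxwell field. As far as we know, no vacuum example has been proved to exist in any dimension. We have two aims:
\begin{enumerate}[(i)]
\item to prove Reall's conjecture in all large odd dimensions;
\item to locate the points at which the new solutions leave the Myers--Perry family.
\end{enumerate}

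Some notation is needed. Throughout,
\[
D=2N+3,\qquad n=2N=D-3 .
\]
Let $S\subset\C^{N+1}$ be the unit sphere, $\eta$ the generator of the Hopf action $z\mapsto e^{i\psi}z$, and $\sigma$ its dual one-form. Then $g_S=\sigma^2+\hat g$, where $\hat g$ is the Fubini--Study metric of $\CP$. Let $\E=\R\times(1,\infty)\times S$, with coordinates $(t,\rho,z)$. By a \emph{black hole} we mean a real analytic Lorentzian solution of \eqref{einstein} on $\E$ with the following properties.
\begin{enumerate}
\item[(B1)] $\partial_t$ is a Killing field. In the Cartesian coordinates $(t,x)$, $x=\rho z$, the derivatives of order $k\le2$ of $g-(-dt^2+|dx|^2)$ are $O(\rho^{3-D-k})$.
\item[(B2)] $g$ extends analytically across a bifurcate Killing horizon at $\rho=1$, whose bifurcation surface is the sphere $S$.
\item[(B3)] $dt$ is timelike, and from every point of $\E$ there are future and past directed timelike curves along which $\rho\to\infty$.
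\end{enumerate}

The main result is an existence theorem.

\begin{theorem}\label{thm:main}
For every sufficiently large odd $D$ there is a black hole whose only Killing fields are the linear combinations of $\partial_t$ and $\eta$. Its horizon is generated by $\partial_t+a\eta$ for some $a\neq0$.
\end{theorem}

Every Myers--Perry metric in dimension $2N+3$ has $N+2$ independent commuting Killing fields. So the theorem has the following consequence.

\begin{corollary}
In all large odd dimensions, the number of Killing fields given by the rigidity theorem is optimal, and the Myers--Perry metrics are not the only stationary, asymptotically flat vacuum black holes with a connected spherical horizon.
\end{corollary}

Our solutions come from the Myers--Perry metrics whose $N+1$ spins are all equal. For $0\le a<1$ put
\begin{equation}\label{param}
\mu=\frac1{1-a^2},\qquad r=\sqrt{\rho^2-a^2},\qquad m=\frac{\mu}{\rho^{n}},\qquad G=1-\frac{mr^2}{\rho^2}.
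\end{equation}
With the horizon scaled to $\rho=1$, this synchronized branch is
\begin{equation}\label{branch}
g_a=-dt^2+\frac{d\rho^2}{G}+\rho^2g_S+m\,(dt-a\sigma)^2,\qquad \mu<N+1 .
\end{equation}
It is invariant under $U(N+1)$. Its horizon is generated by $\partial_t+a\eta$ and has surface gravity $\kappa=\frac12G_\rho(1)\sqrt{1-a^2}$. We say that $a$ is a \emph{bifurcation point} if $g_a$ is a $C^2_{\rm loc}$ limit of black holes that are not isometric to any Myers--Perry metric.

Emparan and Myers \cite{EM} predicted that new black holes branch off from rapidly rotating Myers--Perry solutions. For a single spin such branches were computed numerically in \cite{DSW,EFM}; they keep all the rotational symmetry. The earlier work closest to ours is that of Dias, Figueras, Monteiro, Reall and Santos \cite{DFMRS}. They found stationary zero modes of \eqref{branch} numerically for $D=9$, and proposed that these lead to black holes with a single rotational symmetry. Emparan, Suzuki and Tanabe \cite{EST} located the thresholds by a formal expansion in $1/D$; see also \cite{ST}. For a negative cosmological constant, Delay \cite{Delay} has recently proved a symmetry breaking bifurcation of Poincar\'e--Einstein metrics from static black holes.

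Theorem \ref{thm:main} is the case $j=3$ of the following bifurcation result.

\begin{theorem}\label{thm:bif}
Let $j=3$, or let $j\ge2$ be even. There are constants $D_j,C_j$ such that, for every odd $D\ge D_j$ and every sufficiently small $\varepsilon>0$, there exist $a_\varepsilon\in(0,1)$ and a black hole $g^\varepsilon$ with the following properties.
\begin{enumerate}[(a)]
\item The horizon of $g^\varepsilon$ is generated by $\partial_t+a_\varepsilon\eta$. As $\varepsilon\to0$ we have $g^\varepsilon-g_{a_\varepsilon}\to0$ in $C^2_{\rm loc}$, and
\[
\limsup_{\varepsilon\to0}\Big|\frac1{1-a_\varepsilon^2}-2j\Big|\le\frac{C_j}{D}.
\]
\item The Killing algebra of $g^\varepsilon$ is $\R\partial_t\oplus\R\eta$ if $j=3$, and $\R\partial_t\oplus\R\eta\oplus\mathfrak{so}(N+1)$ if $j$ is even.
\end{enumerate}
In particular, the number of bifurcation points on \eqref{branch} tends to infinity with $D$.
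\end{theorem}

\begin{remark}
The plan of the proof is taken from the work of Tian and Zhang \cite{TZ} on coupled Schr\"odinger equations, which builds on \cite{BDW}. They linearize along an explicit synchronized branch and pass to the sum and the difference of two components. One of these is nondegenerate. The other solves a scalar weighted eigenvalue problem, whose crossings give the bifurcations. Here the two components are the temporal and radial entries of the metric perturbation, and their sum carries the eigenvalue problem. The splitting is only approximate, and we control the error by a Hardy inequality whose constant grows with $D$. The use of $1/D$ as a small parameter comes from the physics literature \cite{KS,EST,ST}.
\end{remark}

Section 2 turns \eqref{einstein} into an elliptic problem near $g_a$. Section 3 analyzes the linearized equation and produces the bifurcations. Section 4 determines the Killing fields of the new solutions and completes the proofs of both theorems.

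\section{Elliptic formulation of the stationary equation}

From now on an integer $j\ge2$ is fixed, $1\le\mu\le2j+1$, and $n$ is large in terms of $j$. The positive constants $C,c$, and those implied in $O(n)$ and $O(1/n)$, depend only on $j$. Statements about function spaces, decay at infinity and small solutions are made for a fixed $n$.

Put
\begin{equation}\label{W}
\phi=\rho^{-n},\qquad y=1-G=\frac{\mu r^2}{\rho^2}\,\phi,\qquad \nu=n-\frac{2a^2}{r^2},\qquad W=\frac{n\nu y}{\rho^2}.
\end{equation}
Then $y(1)=1$, $\rho y_\rho=-\nu y$ and $n/2\le\nu\le n$. Hence $y\le\sqrt\phi$, and
\begin{equation}\label{elem}
G\ge\tfrac12(1-\phi),\qquad y\le\mu\phi,\qquad 0<W\le n^2\rho^{-2}.
\end{equation}

\subsection{Connection and curvature}

Let $U=\rho\sqrt G/r$, so that $U^2=1+a^2/r^2-m$. A prime denotes $d/dr$. Let $\hat e^\alpha$, $3\le\alpha\le n+2$, be a local orthonormal coframe of $\hat g$. Then $g_a=\sum_A(e^A)^2$ for the complex coframe
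\begin{equation}\label{frame}
e^0=-iU(dt-a\sigma),\qquad e^1=\frac{d\rho}{\sqrt G}=\frac{dr}U,\qquad e^2=\frac{\rho^2\sigma-a\,dt}{r},\qquad e^\alpha=\rho\,\hat e^\alpha .
\end{equation}
The dual frame is $e_A$. We write $\ip{\cdot,\cdot}$ for the complex bilinear pairing of tensors given by $g_a$. The tensor $\bar T$ is obtained by conjugating the frame components of $T$, and $|T|^2=\ip{T,\bar T}$.

We have $d\sigma=2\rho^{-2}\J$, where $\J=\frac12J_{\alpha\beta}\,e^\alpha\wedge e^\beta$ and $J$ is the complex structure of $\CP$. Set $f^\alpha=J_{\alpha\beta}e^\beta$ and
\[
p=\frac a{r^2},\qquad q=\frac{aU}{\rho^2},\qquad w=\frac{rU}{\rho^2},\qquad b=\frac{(n+2)arm}{2\rho^4},\qquad K=-\frac{(nr^2-2a^2)m}{2\rho^4}.
\]

\begin{lemma}\label{lem:curv}
The connection forms of $g_a$, defined by $de^A=-\omega_{AB}\wedge e^B$, are
\begin{gather*}
\omega_{01}=U'e^0+ip\,e^2,\qquad \omega_{02}=ip\,e^1,\qquad \omega_{21}=\tfrac Ur e^2+ip\,e^0,\\
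\omega_{0\alpha}=iqf^\alpha,\qquad \omega_{\alpha1}=we^\alpha,\qquad \omega_{2\alpha}=\tfrac1rf^\alpha,\qquad
\omega_{\alpha\beta}=\hat\omega_{\alpha\beta}-J_{\alpha\beta}\big(iq\,e^0+\tfrac1re^2\big).
\end{gather*}
The curvature forms $\Omega_{AB}=\frac12R_{ABCD}\,e^C\wedge e^D$ are
\begin{gather*}
\Omega_{01}=\tfrac12m''e^0\wedge e^1+2ib\J,\qquad
\Omega_{02}=-\frac{nm}{2\rho^2}e^0\wedge e^2,\qquad \Omega_{12}=-\frac{nm}{2\rho^2}e^1\wedge e^2,\\
\Omega_{0\alpha}=Ke^0\wedge e^\alpha+ib\,e^1\wedge f^\alpha,\qquad
\Omega_{1\alpha}=Ke^1\wedge e^\alpha-ib\,e^0\wedge f^\alpha,\qquad
\Omega_{2\alpha}=\frac m{\rho^2}e^2\wedge e^\alpha,\\
\Omega_{\alpha\beta}=\frac{r^2m}{\rho^4}e^\alpha\wedge e^\beta-\frac{a^2m}{\rho^4}\big(f^\alpha\wedge f^\beta+2J_{\alpha\beta}\J\big)+2ibJ_{\alpha\beta}\,e^0\wedge e^1 .
\end{gather*}
Moreover $m''=W+nm\rho^{-2}$.
\end{lemma}

\begin{proof}
Differentiating \eqref{frame} gives $de^1=0$, $de^\alpha=we^1\wedge e^\alpha-\hat\omega_{\alpha\beta}\wedge e^\beta$ and
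\[
de^0=U'e^1\wedge e^0+2iq\J,\qquad de^2=\tfrac Ure^1\wedge e^2+2ip\,e^1\wedge e^0+\tfrac2r\J .
\]
The stated connection forms solve these equations. Insert them in $\Omega_{AB}=d\omega_{AB}+\omega_{AC}\wedge\omega_{CB}$. The result simplifies as stated by $\hat\Omega_{\alpha\beta}=\rho^{-2}(e^\alpha\wedge e^\beta+f^\alpha\wedge f^\beta+2J_{\alpha\beta}\J)$ and the identities
\begin{gather*}
pw=\frac qr,\qquad pq+\frac wr=\frac U{r^2},\qquad \tfrac12(U^2)''-3p^2=-\tfrac12m'',\qquad \frac{UU'}r+p^2=\frac{nm}{2\rho^2},\\
U'q+\frac pr-qw=Uq'+\frac pr+qw=b,\qquad Uw'+w^2=U'w+q^2=-K,\\
\frac1{r^2}-\frac{Uw}r=\frac m{\rho^2},\qquad \frac1{\rho^2}-w^2=\frac{r^2m}{\rho^4},\qquad \frac1{\rho^2}-\frac1{r^2}+q^2=-\frac{a^2m}{\rho^4}.
\end{gather*}
Finally, $m''=n(n+2)mr^2\rho^{-4}-nm\rho^{-2}$, while $W=n(n+2)mr^2\rho^{-4}-2nm\rho^{-2}$.
\end{proof}

Call a tensor field on $\E$ \emph{invariant} if it is preserved by $\partial_t$ and $\eta$. Its frame components form a $\rho$-dependent section of a tensor power of $\C^3\oplus T_\C\CP$ over $\CP$. The vectors $e_0,e_2$ are combinations of $\partial_t$ and $\eta$. So on invariant tensors
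\begin{equation}\label{split}
\nabla_{e_A}=\DD_A+\A_A,\qquad \DD_0=U'\mathsf R,\quad \DD_1=\sqrt G\,\partial_\rho,\quad \DD_2=0,\quad \DD_\alpha=\rho^{-1}\hat\nabla_\alpha .
\end{equation}
Here $\mathsf R$ generates the rotations of the $01$-plane, and $\A_A$ is the algebraic operator formed by the remaining connection coefficients. The $\DD_A$ commute with $T\mapsto\bar T$, and the $\A_A$ are skew for $\ip{\cdot,\cdot}$. Each of $p,q,w,1/r,U/r$ is at most $C/\rho$. Thus, for tensors of rank at most two,
\begin{equation}\label{Abound}
|\A_AT|\le C\rho^{-1}|T|\qquad\text{for each }A .
\end{equation}

\subsection{Regularity at the horizon}

We express regularity at the horizon through imaginary time, as in \cite{GH}. Let $M=\C\times S$, with coordinate $\zeta=se^{i\theta}$ on $\C$, and put $\rho^2=1+s^2$. The substitution
\begin{equation}\label{wick}
dt\mapsto \frac i\kappa\,d\theta,\qquad \sigma\mapsto\sigma+\frac{ia}\kappa\,d\theta
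\end{equation}
identifies complex invariant tensors on $\E$ with complex tensors on $M\setminus\{s=0\}$ preserved by $\partial_\theta$ and $\eta$. Locally it is a complex linear change of two coordinates on which nothing depends. It therefore commutes with all the differential operators used below. Complex conjugation on $\E$ corresponds to conjugation on $M$ followed by $\theta\mapsto-\theta$.

Write $G=s^2\gamma(\rho)$. The function $\gamma$ is analytic and positive on $[1,\infty)$, and $\kappa=\gamma(1)r(1)$. The real coframe
\[
\vartheta^0=\frac s\rho\,d\theta,\qquad\vartheta^1=ds,\qquad\vartheta^2=\rho\sigma,\qquad\vartheta^\alpha=e^\alpha
\]
is orthonormal for an analytic Riemannian metric on $M$. After \eqref{wick},
\[
e^0=\frac{\rho^2\sqrt\gamma\,r(1)}{r\,\gamma(1)}\,\vartheta^0+\frac{ia\sqrt\gamma}{r}\,s\vartheta^2,\qquad
e^1=\frac{\vartheta^1}{\rho\sqrt\gamma},\qquad
e^2=\frac\rho r\,\vartheta^2+\frac{ia\rho}{r\kappa}\,s\vartheta^0 .
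\]
The diagonal coefficients of $e^0$ and $e^1$ agree at $s=0$, and the forms $s\vartheta^0,s\vartheta^1$ are analytic on $M$. Hence $\vartheta^A\mapsto e^A$ is an analytic automorphism of $T^*_\C M$, depending smoothly on $a$. It follows that $g_a$ is a nondegenerate analytic complex metric on $M$. It also follows that the regularity of a tensor on $M$ is a condition on its frame components which does not depend on $a$ and is preserved by $T\mapsto\bar T$.

The volume form of $g_a$ is a constant multiple of $\rho^{n+1}d\rho\,d\theta\,d{\rm vol}_S$. For invariant functions and tensors we write
\[
\int F=\int_{\CP}\int_1^\infty F\,\rho^{n+1}d\rho\,d{\rm vol}_{\hat g},\qquad
|T|_0^2=\int\rho^{-2}|T|^2,\qquad \|T\|^2=\int\sum_A|\DD_AT|^2 .
\]
An invariant tensor of rank at most two is \emph{admissible} if it is $C^2$ on $M$ and $|T|+\rho|\nabla T|=O(\rho^{2-n})$ at infinity. For admissible tensors the divergence theorem on $M$ gives
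\[
\int\ip{\nabla^*\nabla T,\tilde T}=\int\ip{\nabla T,\nabla\tilde T},\qquad \nabla^*\nabla=-\tr_{g_a}\nabla^2 .
\]

\begin{lemma}\label{lem:hardy}
An admissible tensor satisfies $|T|_0\le 3\|T\|/n$. If in addition $\nabla^*\nabla T=0$, then $T=0$.
\end{lemma}

\begin{proof}
At each point of $\CP$,
\[
n\int_1^\infty|T|^2\rho^{n-1}d\rho=-\int_1^\infty(\rho^n-1)\,\partial_\rho|T|^2\,d\rho\le2\int_1^\infty(1-\phi)\,|T|\,|\partial_\rho T|\,\rho^n d\rho .
\]
Since $(1-\phi)^2\le2G$, the Cauchy--Schwarz inequality gives the first claim. By \eqref{Abound} it implies
\begin{equation}\label{Asmall}
\int\sum_A|\A_AT|^2\le Cn|T|_0^2\le \frac Cn\|T\|^2 .
\end{equation}
Thus $\operatorname{Re}\int\ip{\nabla T,\nabla\bar T}\ge(1-Cn^{-1/2})\|T\|^2$, which proves the second claim.
\end{proof}

\subsection{The equation in Bianchi gauge}

Let $\delta=n-1$. Let $\X$ be the Banach space of invariant symmetric two-tensors that are real on $\E$, are of class $C^{2,1/2}$ on $M$, and have Cartesian components in the weighted H\"older space $C^{2,1/2}_\delta(\{|x|\ge2\})$. The weight means decay like $\rho^{-\delta}$, with one more power for each derivative. Define $\Z$ in the same way from $C^{0,1/2}$ and $C^{0,1/2}_{\delta+2}$. Let $\X_1,\Z_1$ be the corresponding spaces of one-forms. We use $U(N+1)$-invariant norms.

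Reality on $\E$ means that the frame components with an odd number of indices $0$ are imaginary and the others are real. The Cartesian components of \eqref{frame} and of its dual are bounded at infinity, and gain one power of $\rho^{-1}$ with each derivative. We may therefore identify the spaces for different $a$ through frame components. Elements of $\X$ and $\X_1$ are admissible.

We fix the gauge as in \cite{Biq}; see \cite{AKW} for the ellipticity of such equations on stationary black holes. Put $\beta_gh=-\operatorname{div}_gh+\frac12d\tr_gh$ and $\delta^*_g\omega=\frac12\Lie_{\omega^\sharp}g$, and define
\[
P(a,h)=2\Ric(g_a+h)+2\delta^*_{g_a+h}\beta_{g_a}h .
\]
For $h$ near $0$ in $\X$, this is a smooth $U(N+1)$-equivariant map into $\Z$. We have $P(a,0)=0$ and
\[
\partial_hP(a,0)=L_a:=\nabla^*\nabla-2\mathring R,\qquad (\mathring Rh)_{AB}=R_{ACBD}h_{CD}.
\]

\begin{lemma}\label{lem:fredholm}
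The operator $L_a:\X\to\Z$ is Fredholm of index zero, and $\nabla^*\nabla:\X_1\to\Z_1$ is an isomorphism.
\end{lemma}

\begin{proof}
On $M$ we have
\[
e_0=\frac{\rho}{rs\sqrt\gamma}\Big(\kappa\partial_\theta-\frac{ias^2}{\rho^2}\eta\Big),\qquad e_1=\rho\sqrt\gamma\,\partial_s,\qquad e_2=\frac{(1-a^2)\eta-ia\kappa\partial_\theta}{r}.
\]
Since $\kappa=\gamma(1)r(1)$, this gives
\[
g_a^{-1}=\rho^2\gamma\,(\partial_s^2+s^{-2}\partial_\theta^2)+\rho^{-2}g_S^{-1}+c_1\partial_\theta^2+c_2\,\partial_\theta\,\eta+c_3\eta^2,
\]
where the $c_i$ are analytic functions of $\rho\in[1,\infty)$. The first two terms are the inverse of an analytic Riemannian metric on $M$. The operator
\begin{equation}\label{modif}
c_1\Lie_{\partial_\theta}^2+c_2\Lie_{\partial_\theta}\Lie_\eta+c_3\Lie_\eta^2
\end{equation}
annihilates invariant tensors, and adding it makes $L_a$ elliptic on $M$.

For large $\rho$, in Cartesian components, $L_a$ is a decaying perturbation of $-\Delta$ on $\R^{n+2}$. The latter is an isomorphism $C^{2,1/2}_\delta\to C^{0,1/2}_{\delta+2}$ because $0<\delta<n$. A cutoff and the interior Schauder estimate therefore bound $\|h\|_\X$ by a multiple of $\|L_ah\|_\Z+\sup_{\rho\le\rho_0}|h|$, for some $\rho_0$. So $L_a$ is a continuous family of semi-Fredholm operators, and its index equals that of $L_0$.

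On $M$, the metric $g_0$ is the Riemannian Schwarzschild metric. For this metric
\[
\nabla^*\nabla\rho^{-\delta}=\delta\rho^{-\delta-2}\big((n-\delta)G+\rho G_\rho\big)\ge\delta\rho^{-\delta-2}.
\]
This barrier, Kato's inequality and an exhaustion of $M$ show that $\nabla^*\nabla$ is an isomorphism at $a=0$. The curvature term is compact, so the index is zero. The same argument applies to $\nabla^*\nabla$ on one-forms, which is injective by Lemma \ref{lem:hardy}.
\end{proof}

\begin{lemma}\label{lem:bh}
If $P(a,h)=0$ and $\|h\|_\X$ is below a threshold independent of $a$, then $\beta_{g_a}h=0$ and $g=g_a+h$ is a black hole. Its horizon is generated by $\partial_t+a\eta$.
\end{lemma}

\begin{proof}
The principal part of $P$ differs from that of $L_a$ by $O(|h|)$. On a compact part of $M$ we add \eqref{modif}, and for large $\rho$ we use Cartesian coordinates. In both regions $h$ is a $C^{2,1/2}$ solution of an analytic elliptic system of second order. Such solutions are analytic \cite{Morrey}.

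Let $\omega=\beta_{g_a}h$. The contracted Bianchi identity gives $2\beta_g\delta_g^*\omega=0$, and Schauder estimates give $\omega\in\X_1$. The operator $2\beta_g\delta^*_g:\X_1\to\Z_1$ depends continuously on $(a,h)$ and equals $\nabla^*\nabla$ at $h=0$. By Lemma \ref{lem:fredholm} it is injective for small $h$. Thus $\omega=0$ and $\Ric(g)=0$.

At infinity the equation gives $\Delta h\in C^{0,1/2}_{2\delta+2}$. Since $2\delta>n$, the Newton potential improves the decay to $h\in C^{2,1/2}_n$. This proves (B1).

Near $s=0$, expand the coefficients of $g$ in powers of $\zeta,\bar\zeta$. Undoing \eqref{wick} means replacing $\zeta,\bar\zeta$ by $\zeta_\pm=se^{\pm\kappa t}$ and using the corotating point $e^{-iat}z$ of $S$. Regard $\zeta_\pm$ as independent real coordinates. The series are invariant under $\zeta_\pm\mapsto\lambda^{\pm1}\zeta_\pm$, so they define a nondegenerate analytic extension of $g$ to all small $|\zeta_+\zeta_-|$. It is real, Lorentzian and Ricci-flat, because this holds for $\zeta_\pm>0$. In these coordinates
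\[
\partial_t+a\eta=\kappa(\zeta_+\partial_{\zeta_+}-\zeta_-\partial_{\zeta_-}).
\]
By invariance, the squared length of this field is divisible by $\zeta_+\zeta_-$, and $g^{-1}(d\zeta_\pm,d\zeta_\pm)$ is divisible by $\zeta_\pm^2$. So $\{\zeta_+\zeta_-=0\}$ is a bifurcate Killing horizon, and (B2) holds.

Finally, $dt$ is a multiple of $ie^0+a\rho^{-1}\sqrt G\,e^2$, and $a\rho^{-1}\sqrt G\le a<1$. This form and the real vector fields $\pm ie_0+\frac12e_1$ stay timelike when the frame components of $h$ are small. Along these fields $\rho\to\infty$, which proves (B3).
\end{proof}

\section{Linearized equation and possible bifurcation parameters}

The bilinear form of $L_a$ is
\[
B(h,\tilde h)=\int\ip{L_ah,\tilde h}=\int\ip{\nabla h,\nabla\tilde h}-2\ip{\mathring Rh,\tilde h}.
\]
We introduce the sum and the difference
\[
u=\tfrac12(h_{00}+h_{11}),\qquad v=\tfrac12(h_{00}-h_{11}).
\]
For trace-free $h,\tilde h$, Lemma \ref{lem:curv} gives
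\begin{equation}\label{Rsplit}
\ip{\mathring Rh,\tilde h}=W\big(u\tilde u-v\tilde v-h_{01}\tilde h_{01}\big)+O(n)\rho^{-2}|h||\tilde h| .
\end{equation}
Indeed, the component $R_{0101}=m''/2$ contributes the first term with $m''$ in place of $W$, and $m''-W=O(n)\rho^{-2}$. The rest of the curvature tensor is a sum of a bounded number of terms with coefficients $O(n)\rho^{-2}$, built from $e^0,e^1,e^2$, $\delta_{\alpha\beta}$ and $J_{\alpha\beta}$. Every resulting contraction is at most $C|h||\tilde h|$. The only factors that could grow with $n$ are the horizontal traces, and these satisfy
\[
J_{\alpha\beta}h_{\alpha\beta}=0,\qquad \Big|\sum_\alpha h_{\alpha\alpha}\Big|=|h_{00}+h_{11}+h_{22}|\le\sqrt3\,|h| .
\]

By \eqref{split}, \eqref{Abound} and \eqref{Rsplit}, trace-free tensors satisfy
\begin{equation}\label{Bsplit}
B(h,\tilde h)=B_0(h,\tilde h)+\sum_A\int\big(\ip{\DD_Ah,\A_A\tilde h}+\ip{\A_Ah,\DD_A\tilde h}\big)+O(n)|h|_0|\tilde h|_0,
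\end{equation}
where
\[
B_0(h,\tilde h)=\int\sum_A\ip{\DD_Ah,\DD_A\tilde h}-2W\big(u\tilde u-v\tilde v-h_{01}\tilde h_{01}\big).
\]
In $B_0(h,\bar h)$, the only negative term involves the sum $u$.

\subsection{A weighted eigenvalue problem}

The radial problem for $u$ is
\begin{equation}\label{eig}
-\rho^{-n-1}\big(\rho^{n+1}Gu_\rho\big)_\rho=\lambda Wu .
\end{equation}
Since $\rho^{n+1}G\phi_\rho=-nG$ and $W=nG_\rho/\rho$, the positive function $\phi$ solves \eqref{eig} with $\lambda=1$. We need a gap above this eigenvalue that is uniform in $n$.

\begin{lemma}\label{lem:gap}
Let $u(\rho)$ be an admissible function with $\int_1^\infty u\,d\rho/\rho=0$. Then
\[
\int_1^\infty W|u|^2\rho^{n+1}d\rho\le(1-c)\int_1^\infty G|u_\rho|^2\rho^{n+1}d\rho .
\]
\end{lemma}

\begin{proof}
Write $u=\phi F$ and use $\phi\in(0,1)$ as the variable. The constraint becomes $\int_0^1F\,d\phi=0$. By \eqref{eig}, an integration by parts and \eqref{elem},
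\[
Q:=\int_1^\infty\big(G|u_\rho|^2-W|u|^2\big)\rho^{n+1}d\rho=n\int_0^1G\phi^2|F_\phi|^2d\phi\ge\frac n2\int_0^1(1-\phi)\phi^2|F_\phi|^2d\phi .
\]
The boundary term $n\rho^nG|u|^2$ vanishes at both ends. The Cauchy--Schwarz inequality now gives
\[
|F(\phi)-F(\tfrac12)|^2\le\frac{2Q}n\,\Theta(\phi),\qquad\Theta(\phi)=\Big|\int_{1/2}^\phi\frac{d\xi}{(1-\xi)\xi^2}\Big| .
\]
Both $\sqrt\Theta$ and $\phi\Theta$ are integrable on $(0,1)$. The first fact and the constraint give $|F(\frac12)|^2\le CQ/n$. The second then gives
\[
\int_1^\infty W|u|^2\rho^{n+1}d\rho=\int_0^1\nu y|F|^2d\phi\le n\mu\int_0^1\phi|F|^2d\phi\le CQ .
\]
This is the claim, with $c=1/(1+C)$.
\end{proof}

We next attach a tensor to the eigenfunction $\phi$. Put
\[
\Pi=(e^0)^2+(e^1)^2-\frac2Dg_a,\qquad \tau=\ip{\Pi,\Pi}=2-\frac4D .
\]
The tensor $\Pi$ is trace-free, smooth on $M$ and annihilated by every $\DD_A$. For trace-free $h$ we have $\ip{h,\Pi}=2u$. For real $Y\in C^{2,1/2}(\CP)$ and $h\in\X$, define
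\[
k_Y=Y\phi\,\Pi\in\X,\qquad Y_h=\frac n\tau\int_1^\infty\ip{h,\Pi}\,\frac{d\rho}\rho\in C^{2,1/2}(\CP).
\]
Let $(\cdot,\cdot)$ and $|\cdot|_2$ be the inner product and norm of $L^2(\CP)$, and set $[Y]^2=|Y|_2^2+n^{-1}|\hat\nabla Y|_2^2$. The definitions give
\begin{equation}\label{dual}
Y_{k_Y}=Y,\qquad \int\rho^{-2}\ip{k_Y,h}=\frac\tau n\,(Y,Y_h).
\end{equation}

\begin{lemma}\label{lem:est}
Let $h\in\X$ be trace-free with $Y_h=0$. Then
\begin{enumerate}[(i)]
\item $\operatorname{Re}B(h,\bar h)\ge c\|h\|^2$;
\item $|B(k_Y,h)|\le Cn^{-1/2}[Y]\,\|h\|$;
\item $B(k_Y,k_{\tilde Y})=\frac2n(\hat\nabla Y,\hat\nabla\tilde Y)-2\mu(Y,\tilde Y)+O(1/n)[Y][\tilde Y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\DD_1h|^2\ge2G|u_\rho|^2$. Lemma \ref{lem:gap}, applied at each point of $\CP$, gives $B_0(h,\bar h)\ge c\|h\|^2$. By \eqref{Asmall}, the other terms in \eqref{Bsplit} are at most $Cn^{-1/2}\|h\|^2$.

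(ii) Write $k=k_Y$. The measure $\phi^2\rho^{n-1}d\rho$ equals $d\phi/n$ on $(0,1)$. Hence $\DD_0k=0$ and
\[
|k|_0^2=\frac\tau n|Y|_2^2,\qquad \int|\DD_1k|^2\le Cn|Y|_2^2,\qquad \int\sum_\alpha|\DD_\alpha k|^2=\frac\tau n|\hat\nabla Y|_2^2 .
\]
We estimate the terms of \eqref{Bsplit} in turn, using $|h|_0\le3\|h\|/n$.

In $B_0(k,h)$ the horizontal derivatives contribute $\frac\tau n(\hat\nabla Y,\hat\nabla Y_h)=0$. By \eqref{eig}, the radial derivatives contribute $2\int WY\phi u$. The potential contributes $-2(1-\frac2D)\int WY\phi u$. So
\[
|B_0(k,h)|=\frac4D\Big|\int WY\phi u\Big|\le Cn|k|_0|h|_0\le Cn^{-1/2}|Y|_2\|h\| .
\]
The last term of \eqref{Bsplit} obeys the same bound. The mixed terms with $A=0,1,2$ are at most
\[
C\sqrt n\,|Y|_2|h|_0+C|k|_0\|h\|\le Cn^{-1/2}|Y|_2\|h\| .
\]
For the horizontal mixed terms, observe that $(\A_\alpha)$ is $\hat\nabla$-parallel, being built from $\hat g$ and $J$ with coefficients that depend only on $\rho$. It is also skew. Integration by parts on $\CP$ therefore gives
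\[
\sum_\alpha\int\ip{\A_\alpha k,\DD_\alpha h}=\sum_\alpha\int\ip{\DD_\alpha k,\A_\alpha h}.
\]
By \eqref{Asmall}, the right side is at most $Cn^{-1}|\hat\nabla Y|_2\|h\|$. This proves (ii).

(iii) We have $\ip{\Pi,\nabla_{e_A}\Pi}=0$ and $\mathring Rg_a=0$. Lemma \ref{lem:curv} gives
\[
\ip{\mathring R\Pi,\Pi}=m''=W+\frac{nm}{\rho^2},\qquad
\ip{\nabla\Pi,\nabla\Pi}=2n(w^2-q^2)+\frac{2U^2}{r^2}-4p^2,
\]
and $w^2-q^2=G\rho^{-2}(1-a^2/r^2)$. By \eqref{eig} we may replace $G\phi_\rho^2$ by $W\phi^2$ under the integral. The terms containing $W$ then combine to $(\tau-2)W=-4W/D$, and
\[
B(k_Y,k_{\tilde Y})=\frac\tau n(\hat\nabla Y,\hat\nabla\tilde Y)+(Y,\tilde Y)\int_0^1\Big[-\frac{4\nu}Dy+2G\Big(1-\frac{a^2}{r^2}\Big)-2\mu\phi+O(1/n)\Big]d\phi .
\]
The functions $\mu r^2/\rho^2$ and $a^2/r^2$ are uniformly Lipschitz in $\log\rho=|\log\phi|/n$. At $\rho=1$ they equal $1$ and $\mu-1$. Up to $O(1/n)$, the last integral is therefore
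\[
\int_0^1\big[-4\phi+2(1-\phi)(2-\mu)-2\mu\phi\big]d\phi=-2\mu .\qedhere
\]
\end{proof}

\subsection{Local bifurcation}

Let $H_l$ be the space of real harmonic polynomials of bidegree $(l,l)$ on $\C^{N+1}$, regarded as functions on $\CP$. These are the eigenspaces of $-\hat\Delta$, with eigenvalues
\[
\lambda_l=2l(2l+n).
\]
They are absolutely irreducible and pairwise inequivalent representations of $U(N+1)$. Let $\pr_j$ be the orthogonal projection onto $H_j$. Lemma \ref{lem:est} suggests that $L_a$ degenerates near $\mu=\lambda_j/n\approx2j$. We therefore work on the interval
\[
I=\{a\in(0,1):|\mu-2j|\le1\}.
\]

\begin{lemma}\label{lem:border}
For $a\in I$, the operator
\[
T_a:\X\times H_j\to\Z\times H_j,\qquad T_a(h,\Lambda)=\big(L_ah-\rho^{-2}k_\Lambda,\ \pr_jY_h\big)
\]
is an isomorphism. Moreover $T_a^{-1}(0,Y)=(h_{a,Y},\chi(a)Y)$, where $Y\mapsto h_{a,Y}$ is linear, injective and $U(N+1)$-equivariant, and $\chi$ is a continuous real function with
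\begin{equation}\label{chi}
\frac{\tau}{2n}\chi(a)=2j-\mu+O(1/n).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $L_ah=\rho^{-2}k_\Lambda$. Taking the trace gives $\nabla^*\nabla\tr h=0$, so $h$ is trace-free by Lemma \ref{lem:hardy}. Put $Y=Y_h$ and $h^\perp=h-k_Y$. Then $Y_{h^\perp}=0$, and \eqref{dual} gives $B(h,\overline{h^\perp})=0$. Parts (i) and (ii) of Lemma \ref{lem:est} yield
\begin{equation}\label{perp}
\|h^\perp\|\le Cn^{-1/2}[Y].
\end{equation}
Now test the equation with $k_{\tilde Y}$. By \eqref{dual}, \eqref{perp} and parts (ii) and (iii),
\begin{equation}\label{reduced}
\frac\tau{2n}(\Lambda,\tilde Y)=\frac1n(\hat\nabla Y,\hat\nabla\tilde Y)-\mu(Y,\tilde Y)+O(1/n)[Y][\tilde Y].
\end{equation}

Assume also that $\pr_jY=0$. Write $Y=Y_-+Y_+$, where $Y_-$ collects the degrees $l<j$ and $Y_+$ the degrees $l>j$. Take $\tilde Y=Y_+-Y_-$. For large $n$ we have $\lambda_l/n\le\mu-\frac12$ if $l<j$, and $\lambda_l/n\ge\mu+1$ if $l>j$. So \eqref{reduced} gives $0\ge(c-C/n)[Y]^2$, and $Y=0$. Then $h=0$ by \eqref{perp}, and $\Lambda=0$. Thus $T_a$ is injective. It has index zero by Lemma \ref{lem:fredholm}, so it is an isomorphism.

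The operator $T_a$ is equivariant. By Schur's lemma, the solution of $T_a(h,\Lambda)=(0,Y)$ satisfies $\Lambda=\chi(a)Y$ and $Y_h\in H_j$, so that $Y_h=Y$. Taking $\tilde Y=Y$ in \eqref{reduced} gives \eqref{chi}.
\end{proof}

The sign change of $\chi$ allows us to use Krasnosel'skii's odd multiplicity argument \cite{Kras} in a fixed-point subspace. For a subgroup $\Gamma\subset U(N+1)$, let $H_j^\Gamma$ be the space of $\Gamma$-invariant elements of $H_j$.

\begin{lemma}\label{lem:bif}
Suppose that $\dim H_j^\Gamma$ is odd. For every small $\varepsilon>0$ there are $a_\varepsilon\in I$, a unit vector $Y_\varepsilon\in H_j^\Gamma$ and a $\Gamma$-invariant $h_\varepsilon\in\X$ such that
\[
P(a_\varepsilon,h_\varepsilon)=0,\qquad \|h_\varepsilon-\varepsilon h_{a_\varepsilon,Y_\varepsilon}\|_\X=O(\varepsilon^2),\qquad \chi(a_\varepsilon)=O(\varepsilon)
\]
as $\varepsilon\to0$ with $n$ fixed.
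\end{lemma}

\begin{proof}
Consider the system
\[
P(a,h)=\rho^{-2}k_\Lambda,\qquad \pr_jY_h=Y .
\]
By Lemma \ref{lem:border}, the implicit function theorem and the compactness of $I$, it has a unique small solution $(h,\Lambda)$ for all $a\in I$ and all small $Y\in H_j$. The solution is smooth in $(a,Y)$. Uniformly in $a$,
\[
h(a,Y)=h_{a,Y}+O(|Y|_2^2),\qquad \Lambda(a,Y)=\chi(a)Y+O(|Y|_2^2).
\]
By uniqueness it is equivariant, so $\Lambda(a,\cdot)$ maps a neighborhood of $0$ in $H_j^\Gamma$ into $H_j^\Gamma$.

By \eqref{chi}, $\chi$ has opposite signs at the two ends of $I$. At either end, the Brouwer degree of $\Lambda(a,\cdot)$ on the ball of small radius $\varepsilon$ in $H_j^\Gamma$ is $(\operatorname{sign}\chi(a))^{\dim H_j^\Gamma}$. These two degrees differ. Hence $\Lambda(a_\varepsilon,\varepsilon Y_\varepsilon)=0$ for some $a_\varepsilon\in I$ and some unit vector $Y_\varepsilon\in H^\Gamma_j$. Take $h_\varepsilon=h(a_\varepsilon,\varepsilon Y_\varepsilon)$.
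\end{proof}

\begin{remark}
By \eqref{chi}, the zeros of $\chi$ satisfy $a^2=1-1/(2j)+O(1/n)$. This agrees with the formal thresholds of \cite{EST}.
\end{remark}

\section{Symmetries of the bifurcating solutions}

We now choose $\Gamma$. Write $\C^{N+1}=V\otimes\C$, where $V=\{\xi\in\R^{N+2}:\sum_i\xi_i=0\}$. For even $j$, let $\Gamma=SO(V)$. For $j=3$, let $\Gamma$ be the symmetric group $\mathfrak S_{N+2}$, acting by permutations of the coordinates. This is the symmetry group of a regular simplex in $V$.

\begin{lemma}\label{lem:group}
The dimension of $H_j^\Gamma$ is $1$ for even $j$, and $5$ for $j=3$. In both cases, the stabilizer in $\mathfrak{su}(N+1)$ of any nonzero $Y\in H_j^\Gamma$ is the Lie algebra of $\Gamma$.
\end{lemma}

\begin{proof}
Every polynomial of bidegree $(l,l)$ is uniquely a harmonic one plus $|z|^2$ times a polynomial of bidegree $(l-1,l-1)$. This decomposition respects invariance and complex conjugation, so we may count complex invariants.

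The $SO(V)$-invariant polynomials are freely generated by $z\cdot z$, $\bar z\cdot\bar z$ and $|z|^2$ \cite{Weyl}. Hence
\begin{equation}\label{so}
\dim H_l^{SO(V)}=1\quad(l\text{ even}),\qquad \dim H_l^{SO(V)}=0\quad(l\text{ odd}).
\end{equation}
In total degree at most $N+2$, the monomials in the power sums $\pi_{kl}=\sum_iz_i^k\bar z_i^{\,l}$, $k+l\ge1$, form a basis of the $\mathfrak S_{N+2}$-invariant polynomials on $\C^{N+2}$. Indeed, they are triangularly related to the orbit sums of monomials. Passing to $V\otimes\C$ removes the generators $\pi_{10},\pi_{01}$, and passing to harmonic polynomials removes $\pi_{11}$. The remaining monomials of bidegree $(3,3)$ are
\[
\pi_{33},\qquad \pi_{30}\pi_{03},\qquad \pi_{21}\pi_{12},\qquad \pi_{31}\pi_{02},\qquad \pi_{13}\pi_{20}.
\]
This proves the dimension formulas.

The stabilizer $\mathfrak k$ of $Y$ is a proper $\Gamma$-invariant subalgebra of
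\[
\mathfrak{su}(N+1)=\mathfrak{so}(V)\oplus i\operatorname{Sym}^2_0V .
\]
For even $j$ it contains $\mathfrak{so}(V)$, and the second summand is irreducible. So $\mathfrak k=\mathfrak{so}(V)$.

Let $j=3$. Under $\mathfrak S_{N+2}$, the space $\mathfrak{so}(V)$ is the irreducible representation of the partition $(N,1,1)$, and $\operatorname{Sym}_0^2V$ is the sum of those of $(N+1,1)$ and $(N,2)$ \cite[Lecture 4]{FH}. These three are inequivalent, so a nonzero $\mathfrak k$ contains one of them. The last two have dimensions $N+1$ and $(N+2)(N-1)/2$. Both exceed the rank $N$ of $\mathfrak{su}(N+1)$, so neither summand is abelian. The brackets of either one therefore span a nonzero invariant subspace of $\mathfrak{so}(V)$, which must be all of $\mathfrak{so}(V)$. Thus $\mathfrak k\ne0$ would make $Y$ invariant under $SO(V)$, contrary to \eqref{so}.
\end{proof}

A Killing field of a bifurcating metric need not be a Killing field of $g_a$, so Lemma \ref{lem:group} does not yet determine the symmetry. The next three lemmas deal with this point. Put $\mathfrak g=\R\partial_t\oplus\mathfrak u(N+1)$.

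\begin{lemma}\label{lem:killMP}
For $a\in I$, the Killing algebra of $(\E,g_a)$ is $\mathfrak g$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:curv}, $R_{ABCD}R_{ABCD}$ is an analytic function of $\rho$, asymptotic to a positive multiple of $\rho^{-2n-4}$. So a Killing field $X$ satisfies $X\rho=0$. It then commutes with $\nabla\rho=G\partial_\rho$, and is a $\rho$-independent field on $\R\times S$. The functions $1,\rho^2,\rho^{-n}$ are linearly independent. By \eqref{branch}, $X$ therefore preserves each of $dt^2$, $g_S$ and $(dt-a\sigma)^2$. Since $a\neq0$, it preserves $dt$, $g_S$ and $\sigma$, which means $X\in\mathfrak g$.
\end{proof}

We shall use the prolonged Killing equation. For any metric $g$, an identity $\Lie_Xg=h$ implies one of the form
\begin{equation}\label{prolong}
\nabla^2X=\operatorname{Rm}*X+\nabla h*g^{-1}.
\end{equation}
This is a linear ordinary differential system for $(X,\nabla X)$ along every curve. It bounds $X$ in $C^2_{\rm loc}$ in terms of the one-jet of $X$ at one point and $C^1_{\rm loc}$ norms of $h$. The bound is uniform along a sequence of metrics converging in $C^2_{\rm loc}$.

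\begin{lemma}\label{lem:nogauge}
Let $a\in I$, $Y\in H_j$ and $h=h_{a,Y}$. Suppose that $L_ah=0$, $\beta_{g_a}h=0$ and $h=\Lie_Xg_a$ for some vector field $X$ on $\E$. Then $Y=0$.
\end{lemma}

\begin{proof}
By ellipticity $h$ is smooth on $M$, and by \eqref{prolong} $X$ is smooth on $\E$. Averaging over $U(N+1)$ against the character of $H_j$, we may assume that $X$ is of isotypic type $H_j$. The center acts trivially on $H_j$, so $[\eta,X]=0$. The field $[\partial_t,X]$ is a Killing field of type $H_j$. As $\mathfrak g$ contains only the types $H_0,H_1$, and $j\ge2$, it vanishes. Thus $X$ is invariant, and \eqref{wick} transfers it to $M\setminus\{s=0\}$.

The system \eqref{prolong} has smooth coefficients on $M$. Integration along radial segments shows that $(X,\nabla X)$ is bounded near $\{s=0\}$, and then so is its derivative. This set has codimension two. Hence $(X,\nabla X)$ has a Lipschitz extension across it, and the extension is smooth by \eqref{prolong}.

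At infinity, in Cartesian components, \eqref{prolong} reads
\[
\partial^2X=O(\rho^{-n-1})\,\partial X+O(\rho^{-n-2})\,X+O(\rho^{-\delta-1}).
\]
By Gronwall's inequality, $|\partial X|+|X|/\rho$ is bounded. So $\partial^2X=O(\rho^{-\delta-1})$. Consequently there is a unique field $X_\infty$, with components affine in $x$, such that
\[
|X-X_\infty|+\rho\,|\partial(X-X_\infty)|=O(\rho^{1-\delta}).
\]
By uniqueness $X_\infty$ is also of type $H_j$. But the affine fields commuting with $\eta$ contain only the types $H_0,H_1$. So $X_\infty=0$, and $X$ is admissible.

Finally $\nabla^*\nabla X^\flat=\beta_{g_a}h=0$. Lemma \ref{lem:hardy} gives $X=0$. Hence $h=0$ and $Y=0$.
\end{proof}

By Lemma \ref{lem:group}, Lemma \ref{lem:bif} applies to our group $\Gamma$. Put
\[
g^\varepsilon=g_{a_\varepsilon}+h_\varepsilon,\qquad \mathfrak g_\Gamma=\R\partial_t\oplus\R\eta\oplus\operatorname{Lie}\Gamma .
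\]

\begin{lemma}\label{lem:kill}
For all small $\varepsilon>0$, the Killing algebra of $(\E,g^\varepsilon)$ is $\mathfrak g_\Gamma$.
\end{lemma}

\begin{proof}
The elements of $\mathfrak g_\Gamma$ are Killing fields by construction. Suppose that, along a sequence $\varepsilon\to0$, the metric $g^\varepsilon$ has a Killing field $X_\varepsilon\notin\mathfrak g_\Gamma$. We pass to subsequences freely. Then $a_\varepsilon\to a$, $Y_\varepsilon\to Y\in H_j^\Gamma\setminus\{0\}$, and $h_\varepsilon/\varepsilon\to h:=h_{a,Y}$ in $\X$. Lemmas \ref{lem:bif} and \ref{lem:bh} give $L_ah=0$ and $\beta_{g_a}h=0$.

Fix a point of $\E$ and an inner product on the one-jets of vector fields at that point. Write $\mathsf jX$ for the jet of $X$. After subtracting an element of $\mathfrak g_\Gamma$ and scaling, $\mathsf jX_\varepsilon$ is a unit vector orthogonal to $\mathsf j\mathfrak g_\Gamma$. By \eqref{prolong}, $X_\varepsilon$ is bounded in $C^2_{\rm loc}$. Decompose
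\[
X_\varepsilon=Z_\varepsilon+X^\perp_\varepsilon,\qquad Z_\varepsilon\in\mathfrak g,\qquad \mathsf jX^\perp_\varepsilon\perp\mathsf j\mathfrak g .
\]
The Killing equation becomes
\begin{equation}\label{almost}
\Lie_{X^\perp_\varepsilon}\,g_{a_\varepsilon}=-\Lie_{X_\varepsilon}h_\varepsilon=O(\varepsilon)\quad\text{in }C^1_{\rm loc}.
\end{equation}

We claim that $|\mathsf jX^\perp_\varepsilon|=O(\varepsilon)$. Otherwise, by \eqref{prolong} and \eqref{almost}, a subsequence of $X^\perp_\varepsilon/|\mathsf jX^\perp_\varepsilon|$ converges in $C^1_{\rm loc}$ to a Killing field of $g_a$. Its jet is a unit vector orthogonal to $\mathsf j\mathfrak g$, which contradicts Lemma \ref{lem:killMP}.

It follows that $X^\perp_\varepsilon/\varepsilon$ converges in $C^1_{\rm loc}$ to a field $X$. Also $X_\varepsilon$ and $Z_\varepsilon$ converge to the same $Z\in\mathfrak g$, and $Z\notin\mathfrak g_\Gamma$ by the normalization. Dividing \eqref{almost} by $\varepsilon$ and using equivariance, we obtain
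\[
-\Lie_Xg_a=\Lie_Zh=h_{a,ZY}.
\]
Since $Z$ is a Killing field of $g_a$, this tensor is annihilated by $L_a$ and $\beta_{g_a}$. Lemma \ref{lem:nogauge} gives $ZY=0$. Lemma \ref{lem:group} then gives $Z\in\mathfrak g_\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bif} and \ref{thm:main}]
By Lemmas \ref{lem:bif} and \ref{lem:bh}, $g^\varepsilon$ is a black hole with horizon generator $\partial_t+a_\varepsilon\eta$. The rest of (a) follows from Lemma \ref{lem:bif} and \eqref{chi}. Part (b) is Lemma \ref{lem:kill}.

An abelian subalgebra of $\mathfrak g_\Gamma$ has dimension at most $2+(N+1)/2<N+2$. So $g^\varepsilon$ is not a Myers--Perry metric, and every limit point of $a_\varepsilon$ is a bifurcation point. For any finite set of values of $j$, these points are distinct once $D$ is large. This proves Theorem \ref{thm:bif}. Taking $j=3$ proves Theorem \ref{thm:main}.
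\end{proof}

\begin{remark}
We have not computed the threshold $D_3$. The argument does not cover low dimensions such as $D=5$. Nor does it cover even dimensions, where the branch with equal spins has cohomogeneity two. The behavior of the new solutions far from the Myers--Perry branch is also left open.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AKW} A. Adam, S. Kitchen, T. Wiseman, A numerical approach to finding general stationary vacuum black holes, Class. Quantum Grav. 29 (2012), 165002.
\bibitem{BDW} T. Bartsch, E. N. Dancer, Z.-Q. Wang, A Liouville theorem, a-priori bounds, and bifurcating branches of positive solutions for a nonlinear elliptic system, Calc. Var. Partial Differential Equations 37 (2010), 345--361.
\bibitem{Biq} O. Biquard, M\'etriques d'Einstein asymptotiquement sym\'etriques, Ast\'erisque 265 (2000).
\bibitem{Delay} E. Delay, Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields, arXiv:2611.30754.
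\bibitem{DFMRS} \'O. J. C. Dias, P. Figueras, R. Monteiro, H. S. Reall, J. E. Santos, An instability of higher-dimensional rotating black holes, JHEP 05 (2010), 076.
\bibitem{DSW} \'O. J. C. Dias, J. E. Santos, B. Way, Rings, ripples, and rotation: connecting black holes to black rings, JHEP 07 (2014), 045.
\bibitem{EFM} R. Emparan, P. Figueras, M. Mart\'inez, Bumpy black holes, JHEP 12 (2014), 072.
\bibitem{EHNO} R. Emparan, T. Harmark, V. Niarchos, N. A. Obers, New horizons for black holes and branes, JHEP 04 (2010), 046.
\bibitem{EM} R. Emparan, R. C. Myers, Instability of ultra-spinning black holes, JHEP 09 (2003), 025.
\bibitem{ER} R. Emparan, H. S. Reall, A rotating black ring solution in five dimensions, Phys. Rev. Lett. 88 (2002), 101101.
\bibitem{EST} R. Emparan, R. Suzuki, K. Tanabe, Instability of rotating black holes: large $D$ analysis, JHEP 06 (2014), 106.
\bibitem{FH} W. Fulton, J. Harris, Representation Theory: A First Course, Springer, 1991.
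\bibitem{GH} G. W. Gibbons, S. W. Hawking, Action integrals and partition functions in quantum gravity, Phys. Rev. D 15 (1977), 2752--2756.
\bibitem{HIW} S. Hollands, A. Ishibashi, R. M. Wald, A higher dimensional stationary rotating black hole must be axisymmetric, Comm. Math. Phys. 271 (2007), 699--722.
\bibitem{KL} D. Katona, J. Lucietti, Supersymmetric black holes with a single axial symmetry in five dimensions, Comm. Math. Phys. 399 (2023), 1151--1201.
\bibitem{KS} B. Kol, E. Sorkin, On black-brane instability in an arbitrary dimension, Class. Quantum Grav. 21 (2004), 4793--4804.
\bibitem{Kras} M. A. Krasnosel'skii, Topological Methods in the Theory of Nonlinear Integral Equations, Pergamon, 1964.
\bibitem{MI} V. Moncrief, J. Isenberg, Symmetries of higher dimensional black holes, Class. Quantum Grav. 25 (2008), 195015.
\bibitem{Morrey} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, Amer. J. Math. 80 (1958), 198--218.
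\bibitem{MP} R. C. Myers, M. J. Perry, Black holes in higher dimensional space-times, Ann. Physics 172 (1986), 304--347.
\bibitem{Reall} H. S. Reall, Higher dimensional black holes and supersymmetry, Phys. Rev. D 68 (2003), 024024.
\bibitem{ST} R. Suzuki, K. Tanabe, Stationary black holes: large $D$ analysis, JHEP 09 (2015), 193.
\bibitem{TZ} R. Tian, Z. Zhang, Existence and bifurcation of solutions for a double coupled system of Schr\"odinger equations, Sci. China Math. 58 (2015), 1607--1620.
\bibitem{Weyl} H. Weyl, The Classical Groups, Princeton University Press, 1939.
\end{thebibliography}

\end{document}
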